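\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\supp}{supp}
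\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Id}{Id}

\title[The Calder\'on problem below Lipschitz regularity]{The three-dimensional anisotropic Calder\'on problem below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p>2$. We show that the Dirichlet-to-Neumann map on one boundary patch determines a compact three-manifold, a metric of class $W^{2,p}$ and a potential of class $L^p$, up to diffeomorphism and conformal gauge. The coefficients are assumed smooth only near the patch. The result covers $C^2$ metrics and $H^s$ metrics for every $s>2$, and the metrics need not be Lipschitz. The proof rests on a quantitative conformal deformation to negative sectional curvature that is controlled by the $L^2$ norm of the curvature.
\end{abstract}
\maketitle

\section{Introduction}

The anisotropic Calder\'on problem was recently solved for smooth coefficients. This paper treats rough coefficients in dimension three. We prove uniqueness from local data for metrics whose curvature is slightly better than square integrable, together with an unknown potential of the same integrability.

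\subsection{The boundary value problem}
Let $M$ be a compact connected smooth three-manifold with nonempty boundary, and let $p>2$. Let $g$ be a Riemannian metric with coefficients in $W^{2,p}$, and let $q\in L^p(M)$. All functions are real. Put
\[
 L_{g,q}=-\Delta_g+q,\qquad \Delta_g=\divg_g\nabla_g,
\]
and suppose that the Dirichlet problem for $L_{g,q}$ is uniquely solvable. Fix a nonempty open set $\Gamma\subset\p M$. For $f\in C_c^\infty(\Gamma)$ let $u_f$ solve $L_{g,q}u_f=0$ with boundary value $f$. The local Dirichlet-to-Neumann map is the form
\[
 \Lambda^\Gamma_{g,q}(f,f')=\int_M\bigl(\pair{du_f}{du_{f'}}_g+qu_fu_{f'}\bigr)\,dV_g,\qquad f,f'\in C_c^\infty(\Gamma).
\]

\subsection{The gauge and the main result}
For positive $c\in W^{2,p}$, the pair
\begin{equation}\label{gauge}
 g_c=c^4g,\qquad q_c=c^{-5}L_{g,q}c
\end{equation}
is again in $W^{2,p}\times L^p$, and $L_{g_c,q_c}(u/c)=c^{-5}L_{g,q}u$. This change does not affect the data when $c$ has the Cauchy data $(1,0)$ on $\Gamma$. Neither does a diffeomorphism that is the identity on $\Gamma$. Write $M^\circ$ for the interior and $M^\Gamma=M^\circ\cup\Gamma$.

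\begin{thm}\label{main}
Let $p>2$, and let $(M_j,g_j,q_j)$, $j=1,2$, be as above, with a common open boundary portion $\Gamma\ne\emptyset$ near which $g_j$ and $q_j$ are smooth. If $\Lambda^\Gamma_{g_1,q_1}=\Lambda^\Gamma_{g_2,q_2}$, then there are a diffeomorphism $J:M_1^\Gamma\to M_2^\Gamma$ of class $W^{3,p}_{\rm loc}$ and a positive $c\in W^{2,p}_{\rm loc}(M_1^\Gamma)$ such that
\begin{equation}\label{conclusion}
 J^*g_2=c^4g_1,\qquad J^*q_2=c^{-5}L_{g_1,q_1}c.
\end{equation}
On $\Gamma$ one has $J=\Id$, $c=1$ and $\p_\nu c=0$. Moreover, $u_f^1=c\,J^*u_f^2$ for every $f\in C_c^\infty(\Gamma)$.
\end{thm}

\begin{cor}[Laplace and Helmholtz equations]\label{helm}
If in addition $q_1$ and $q_2$ are the same constant, then $J$ is an isometry.
\end{cor}

Both metrics may be rough, and there is no smallness or topological assumption. For $p$ close to $2$, the class contains metrics with unbounded Christoffel symbols and H\"older exponent close to $1/2$. Smoothness near $\Gamma$ is used only for boundary determination, and $\Gamma$ can be as small as desired. The version with interior measurements, Theorem~\ref{global}, does not need it.

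We do not settle the problem for all Lipschitz metrics, a class that neither contains nor is contained in ours. The endpoint $p=2$ and dimensions above three are also left open, and we do not claim that the exponent is sharp.

\subsection{Relation to earlier work}
Calder\'on's question~\cite{Cal} was answered for smooth scalar conductivities by Sylvester and Uhlmann~\cite{SU}. For scalar conductivities there is an extensive low-regularity theory; see \cite{CR,Hab,CJLT}. It is based on complex exponentials, which are not available for a general metric.

Real analytic metrics were treated in \cite{LeeU,LasU}, and by the Poisson embedding in \cite{LLS}. C\^arstea, Liimatainen, Lin and Trad~\cite{CLLT} added an unknown analytic potential by means of a conformal Poisson embedding. Their paper is our starting point. We take from it the gauge at the boundary, the coordinates formed from quotients of solutions, and the idea of excluding boundary limits by a blow-up of curvature.

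Uniqueness for smooth metrics from one patch was proved by OpenAI~\cite{OA1}; see \cite{OA2} for connections and \cite{CO} for a formalization. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann~\cite{CFKU} simplified the argument and included smooth magnetic and electric potentials. These results hold in all dimensions $n\ge3$ and are the closest to ours. Several ideas used below come from \cite{OA1,CFKU}:
\begin{itemize}
\item local solutions are transferred across the edge of the known region;
\item a regularized radius function defines a conformal metric of negative curvature, whose distance function is convex;
\item the transfer fixes affine functions in harmonic coordinates, which gains two powers of the radius.
\end{itemize}
In those papers the radius function dominates the curvature of $g$ pointwise. Here the curvature is unbounded, so this is impossible. We do not use their theorems.

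Some regularity is necessary. Uniqueness from local data fails for H\"older metrics~\cite{DKN}, and uniqueness from full data fails for bounded measurable conductivities~\cite{OA3}. For unique continuation below Lipschitz regularity in terms of moduli of continuity, see \cite{Jez}.

Every smooth compact three-manifold with boundary is conformal to a negatively curved one \cite{Yuan}; see also \cite{GSW}. We need control of the conformal factor by the $L^2$ norm of the curvature. The inequality that provides it is related to Serre's compensated integrability~\cite{Ser}. Our weighted estimate is modelled on H\"ormander's estimate for $\bar\p$~\cite{Hor}.

\subsection{Outline of the proof}
The main task is local. Two operators $\divg A_j\nabla$, written in harmonic coordinates, agree on one side of a sphere, together with their Green operators. We must show that $h=A_2-A_1$ vanishes slightly beyond the sphere.

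Choose a large frequency function $\lambda(x)$, and suppose that $h$ is slightly smaller than $\lambda^{-3/2}$ in $L^2$. We smooth the first metric at a scale close to $\lambda^{-2/3}$ and multiply it by a factor close to $\lambda^2$. The factor is chosen so that the curvature is negative, and large enough in absolute value to dominate both $h$ and the smoothing error. Its existence follows by duality from an inequality for positive semidefinite matrix measures. This is the step that needs dimension three.

On the resulting Hadamard manifold we solve a pair of equations, one in each of two variables, with a convex weight. Green's formula on the diagonal then improves the bound for $h$ by a power of $\lambda$. A continuity argument lets $\lambda$ tend to infinity near the point in question.

\smallskip\noindent\textbf{Organization of the paper.} Section~\ref{s:bd} passes from boundary to interior data. Section~\ref{s:P} introduces the Poisson embedding and the transfer of solutions. Section~\ref{s:conf} constructs the conformal factor, Section~\ref{s:loc} proves local uniqueness, and Section~\ref{s:glob} completes the proof. The appendices contain the weighted estimate and a three-ball inequality. We assume $2<p<3$, which is no restriction. Unmarked norms are $L^2$ norms, and $B_r=B(0,r)\subset\R^3$.

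\section{Boundary determination}\label{s:bd}

\begin{lem}\label{cap}
Assume the hypotheses of Theorem~\ref{main}, and let $x_0\in\Gamma$. After gauge changes \eqref{gauge} by factors that equal one and have equal normal derivatives on $\Gamma$ near $x_0$, one can attach a common connected open cap $O$ near $x_0$ with the following properties. The extended coefficients on the resulting compact manifolds $N_j$ agree on $O$ and are smooth near $\overline O$. The potentials vanish near $x_0$. The Dirichlet inverses $G_j$ on $N_j$ exist, and
\begin{equation}\label{Geq}
 G_1F=G_2F\quad\text{in }O,\qquad F\in C_c^\infty(O).
\end{equation}
\end{lem}
\begin{proof}
As in \cite[Section~2]{CLLT}, take $f_0\in C_c^\infty(\Gamma)$ equal to one near $x_0$, and use smooth positive factors equal to $u^j_{f_0}$ near $x_0$. The new potentials vanish there. For data supported near $x_0$, the new forms are
$\Lambda^\Gamma_{g_j,q_j}(f,f')-\Lambda^\Gamma_{g_j,q_j}(f_0,ff')$, so they agree. The symbol of this form determines the Taylor series of the metric in boundary normal coordinates~\cite{LeeU}. In these coordinates the two metrics therefore have a common smooth extension to a small cap.

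Add a multiple of a nonzero function $0\le q_0\in C_c^\infty(O)$ to both potentials. By unique continuation (Section~\ref{s:P}), the Dirichlet eigenvalues increase strictly with the multiple. We can thus make both operators invertible. The trace of $G_1F$ on $\p M_1$ is smooth and supported near $x_0$. Solve the Dirichlet problem on $M_2$ with this trace. The normal derivatives match, so this solution and $G_1F|_O$ together form $G_2F$.
\end{proof}

\section{Poisson embedding and transfer of solutions}\label{s:P}

\subsection{Unique continuation and $Z$-coordinates}
Near each point, $L_{g,q}$ has a positive $W^{2,p}$ solution, and \eqref{gauge} removes the potential. Harmonic coordinates for the new metric are of class $W^{3,p}$. In them the equation becomes
\[
 \divg(A\nabla v)=A:\nabla^2v=0,\qquad A=\sqrt{\det g}\,g^{-1}\in W^{2,p},\qquad \divg A=0.
\]
Conversely, $g=(\det A)A^{-1}$. A linear change and a dilation make $A$ close to $I$. The next lemma is proved in Appendix~\ref{a:three}.

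\begin{lem}\label{three}
Let $\divg A=0$, with $\norm{A-I}_{W^{2,p}(B_4)}$ small. For concentric balls in $B_4$ of radii $r_1<r_2<r_3\le4r_1$, every solution in the largest ball satisfies
\[
 \norm v_{r_2}\le C\norm v_{r_1}^{1-\theta}\norm v_{r_3}^\theta .
\]
Here $C$ and $\theta\in(0,1)$ depend only on $p$ and the ratios of the radii, and $\theta\lesssim(r_2-r_1)/(r_3-r_2)$.
\end{lem}

In particular, $L_{g,q}$ has unique continuation from open sets. Let $G$ be its Dirichlet inverse on a compact connected manifold $N$, and let $O\subset N^\circ$ be nonempty and open. The Poisson embedding is
\[
 P(x)[F]=(GF)(x),\qquad F\in C_c^\infty(O).
\]
The usual Runge argument applies; see \cite{LLS,CLLT}. Thus solutions on finitely many small disjoint balls are $L^2$ limits of functions $GF$. By interior estimates, values and first derivatives of quotients converge as well. Consequently $P(x)\ne0$ for $x\in N^\circ$, and $P(x)$ and $P(y)$ are proportional only if $x=y$. Also, each interior point has \emph{$Z$-coordinates}
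\[
 Z=(GF_1,GF_2,GF_3)/GF_0,\qquad GF_0>0.
\]
They are harmonic for the metric $(GF_0)^4g$.

\subsection{The local problem}
Fix $\phi\in C_c^\infty(B_3)$ equal to $|x|^2$ on $B_2$, and a small absolute constant $c_1>0$. Set
\[
 t(x)=x_3+c_1\phi(x),\qquad \cH=B_4\cap B(-e_3/c_1,1/c_1).
\]
Then $t\ge c_1|x|^2/2$ on $B_2\setminus\cH$.

\begin{definition}\label{pairdef}
A \emph{matched pair} consists of operators $L_j=\divg A_j\nabla$ on $B_4$ and symmetric operators $G_j:L^{6/5}(B_4)\to L^6(B_4)$ of norm at most $C_0$, such that $L_jG_j=\Id$ and:
\begin{enumerate}
\item $A_j$ is symmetric, $\divg A_j=0$, and $\norm{A_j-I}_{W^{2,p}(B_4)}\le\eps$;
\item $A_1=A_2$ in $\cH$, and $G_1F=G_2F$ in $\cH$ whenever $F$ vanishes outside $\cH$.
\end{enumerate}
\end{definition}

Magnifying about the origin preserves these conditions and the constant $C_0$.

\begin{thm}[Local uniqueness]\label{local}
If $\eps$ is small, depending on $p$ and $C_0$, then $A_1=A_2$ near the origin.
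\end{thm}

The proof is in Section~\ref{s:loc}. The Green operators enter it only through the following lemma.

\begin{lem}[Transfer]\label{transfer}
There are $0<r_1\ll r_0\ll1$, depending only on $p$ and $C_0$, with the following properties.
\begin{enumerate}
\item For each solution of $L_1u=0$ in $B_{1/2}$ there is a unique solution $Tu$ of $L_2Tu=0$ in $B_{r_0}$ that equals $u$ in $\cH\cap B_{r_0}$. It satisfies $\norm{Tu}\lesssim\norm u$. The map $T$ fixes affine functions.
\item Put $t_1=c_1r_1^2/8$. If $L_1u=0$ in $B_1$, then
\begin{equation}\label{carrier}
 \norm{Tu-u}_{C^1(r_0/2\le|x|\le3r_0/4)}\lesssim\norm u_{L^2(B_1\cap\{t>3t_1\})}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $S=B(-2e_3,1/2)$, and define $\mathcal A:L^2(S)\to L^2(B_{1/4})$ by $\mathcal AF=G_1F$. For $e\in L^2(B_{1/4})$, the function $G_1e$ is a solution outside $\overline B_{1/4}$ and equals $\mathcal A^*e$ on $S$. If $\vartheta\in C_c^\infty(B_{1/2})$ is one on $B_{1/3}$, then $\pair ue=\pair{L_1(\vartheta u)}{G_1e}$. A chain of three-ball inequalities gives $\theta_0>0$ with
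\[
 |\pair ue|\lesssim\norm u\,\norm e^{1-\theta_0}\norm{\mathcal A^*e}^{\theta_0}.
\]
Let $u_m$ be the spectral component of $u|_{B_{1/4}}$ for $(\mathcal A\mathcal A^*)^{1/2}$ in $(2^{-m-1},2^{-m}]$. It follows that $u=\sum u_m$ and $\norm{u_m}\lesssim2^{-m\theta_0}\norm u$. Also $u_m=\mathcal AF_m$ with $\norm{F_m}\le2^{m+1}\norm{u_m}$.

The solution $G_2F_m$ equals $u_m$ in $\cH\cap B_{1/4}$. Apply Lemma~\ref{three} with center $-e_3/16$ and radii $1/16$, $1/16+r_0$, $1/8$. For small $r_0$ we get $\norm{G_2F_m}_{L^2(B_{r_0})}\lesssim2^{m\theta_0/2}\norm{u_m}$. Put $Tu=\sum G_2F_m$. Uniqueness is unique continuation, and affine functions solve both equations.

(2) Let $f\in L^2$ be supported in $r_0/4<|x|<r_0$. By (1) and the Hahn--Banach theorem, there is $f'\in L^2(B_{1/2})$ with $\norm{f'}\lesssim\norm f$ and $\pair f{Tu}=\pair{f'}u$ for all $u$. We have $TG_1F=G_2F$ for sources $F$ in $\cH\setminus\overline B_{1/2}$. By symmetry, $G_1f'=G_2f$ in that set.

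Apply (1) at a smaller scale, with the indices interchanged, to $G_2f$ on $B_{r_0/4}$. We obtain an $L_1$-solution near $\overline B_{r_1}$, $r_1=r_0^2/4$, that equals $G_2f$ in $\cH$. Together with $G_2f$ on $\cH$ and $G_1f'$ outside $\overline B_{1/2}$, it defines a function $v$ satisfying $L_1v=f$ outside
\[
 K=\overline B_{1/2}\setminus(\cH\cup B_{r_1})\subset\{t\ge4t_1\}.
\]
Let $\vartheta$ vanish near $K$, with $1-\vartheta\in C_c^\infty(B_1\cap\{t>3t_1\})$. Then $\vartheta v-G_1f'$ has compact support in $B_1$. Pairing its image under $L_1$ with $u$ gives
\[
 \pair f{Tu-u}=\pair{(\vartheta-1)f+[L_1,\vartheta]v}{u}.
\]
This proves the $L^2$ form of \eqref{carrier} on the larger annulus. There $L_2(Tu-u)=(A_1-A_2):\nabla^2u$ is supported in $K$, so interior estimates give \eqref{carrier}.
\end{proof}

\section{Conformal factors controlled by the $L^2$ curvature}\label{s:conf}

For symmetric $3\times3$ matrices, define a symmetric trilinear form and a divergence-free tensor by
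\[
 D(A,B,C)=\epsilon_{iab}\epsilon_{jcd}A_{ac}B_{bd}C_{ij},\qquad
 (\inc g)_{ij}=\epsilon_{iab}\epsilon_{jcd}\p_a\p_cg_{bd}.
\]
We have $D(I,B,B)=(\tr B)^2-|B|^2$, and $D(A,B,B)\ge0$ if $A,B\ge0$. Let $g$ be uniformly close to $I$. Let $\pi$ be a plane with Euclidean unit normal $\nu$, and let $\mathfrak a$ be its squared $g$-area element. The coordinate formula for curvature and the conformal transformation law give
\begin{equation}\label{curv}
 -e^{2v}K_{e^{2v}g}(\pi)=\frac{D(g,\p^2v,\nu\otimes\nu)+\frac12\inc g(\nu,\nu)}{\mathfrak a}
 +|\nabla^\perp v|_g^2+O\bigl(|\p g|^2+|\p g||\p v|\bigr).
\end{equation}
Here $\nabla^\perp$ is the component normal to $\pi$, and $D(g,B,\nu\otimes\nu)/\mathfrak a$ is the $g$-trace $\tr_\pi B$.

Fix a small dyadic number $d$, and put $\sL=\log(1/d)$. For a probability measure $\mu$ on $\overline B_1$, set
\[
 \Theta_a=\sup_{z\in\R^3,\ d\le r\le1}r^{-a}\mu(\overline B(z,r)),\qquad 1\le\Theta_{3/2}\le\Theta_2.
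\]
Call a function $F\ge0$ \emph{$\eps_1$-small} if it is constant on the dyadic cubes of side $d$ and
\[
 \int F(x+z)\,d\mu(x)\le\eps_1(\Theta_2+\sL\Theta_{3/2})\quad\text{for all $\mu$ and $z$}.
\]
There are two basic examples. Let $Q$ run through the dyadic cubes of some side $d'\in[d,1]$. First, $\sum F_Q1_Q$ is $C\sum d'^2F_Q$-small. Second, put $f^\sharp=(\avg_{3Q}|f|^6)^{1/6}$ on $Q$. Then
\begin{equation}\label{trace}
 \int f^\sharp(x+z)^2\,d\mu(x)\lesssim\Theta_{3/2}\norm f_{H^1}^2,
\end{equation}
so $\sL(f^\sharp)^2$ is $C\norm f_{H^1}^2$-small. Indeed, the Sobolev--Poincar\'e inequality bounds $f^\sharp$ by $C\norm f$ plus the sum of $Cr^{-1/2}\norm{\nabla f}_{L^2(3Q')}$ over the dyadic cubes $Q'\supset Q$ of side $r\le1$. The terms of side $r$ have $L^2(\mu)$ norm $\lesssim r^{1/4}\Theta_{3/2}^{1/2}\norm{\nabla f}$, and these bounds are summable.

\begin{prop}\label{bend}
For each $\delta\in(0,1)$ there is $\eps_1>0$ with the following property. Let $d\le\eps_1$, let $F$ be $\eps_1$-small, and let $g$ be a smooth metric on $\R^3$, equal to $I$ outside $B_2$, such that
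\[
 \sum_{j\le20}d^j\norm{\nabla^j(g-I)}_{H^2}\le\eps_1.
\]
Then there are a smooth function $\chi$ and a Lipschitz function $k$ on $\overline B_1$ such that
\begin{gather}
 |\chi|\le\delta\sL,\qquad|\nabla k|\le Ck/d,\label{b1}\\
 F+\sL\sum_{j=1}^4d^{2j-2}|\nabla^jg|^2+\sL^{-1}|\nabla\chi|^2+\sum_{j=2}^4d^{2j-2}|\nabla^j\chi|^2\le\delta k,\label{b2}\\
 D(g,\nabla^2\chi,\nu\otimes\nu)+\tfrac12\inc g(\nu,\nu)+\delta\sL-k>0\qquad(|\nu|=1).\label{b3}
\end{gather}
All derivatives are Euclidean, and $C$ is absolute.
\end{prop}
\begin{proof}
The pairs $(\chi,k)$ satisfying \eqref{b1} and \eqref{b2} form a convex set. The left side of \eqref{b3} is an affine map from this set into $C(\overline B_1\times S^2)$. By the Hahn--Banach theorem, it suffices to find, for each probability measure $\mu$ on $\overline B_1\times S^2$, a pair for which that left side has positive integral. Define $\Theta_a$ using the first marginal of $\mu$. We take $\chi=\chi_1+\chi_2+\chi_3$, with a parameter $\delta_1\ll\delta$.

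\emph{Two convex bumps.} Choose balls $\overline B(z_i,r_i)$, $i=1,2$, that attain $\Theta_{3/2}$ and $\Theta_2$ up to a factor of two. Put $\varrho_i^2=r_i^2+|x-z_i|^2_{g(z_i)}$. For the constant metric $g(z_i)$, the trace of $\nabla^2\varrho_i^{1/2}$ on any plane is at least $\varrho_i^{-3/2}/4$. That of $\nabla^2\log\varrho_i$ is at least $2r_i^2\varrho_i^{-4}$. Moreover, $|g(x)-g(z_i)|\lesssim\eps_1\varrho_i^{1/2}$. Hence the functions
\[
 \chi_1=\delta_1\sL\varrho_1^{1/2},\qquad\chi_2=\delta_1(\log\varrho_2+\varrho_2^{1/2})
\]
satisfy
\begin{equation}\label{gain}
 \int D(g,\nabla^2(\chi_1+\chi_2),\nu\otimes\nu)\,d\mu\gtrsim\delta_1\Theta,\qquad
 \Theta:=\Theta_2+\sL\int\varrho_1^{-3/2}d\mu\gtrsim\Theta_2+\sL\Theta_{3/2}.
\end{equation}

\emph{The curvature term.} Let $\sN_0\ge0$ be the matrix measure on $\R^3$ obtained by integrating $\nu\otimes\nu\,d\mu$ in $\nu$. The operator $S_d=(1-d^2\Delta)^{-10}$ has a positive kernel, so $\sN=S_d\sN_0\ge0$. Define
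\[
 \varphi=\Delta^{-2}\divg\divg\sN,\qquad\sN'=\sN-\nabla^2\varphi,\qquad\varphi'=\Delta^{-1}\tr\sN'.
\]
Both $\varphi$ and $\varphi'$ are convolutions of $\sN$ with kernels homogeneous of degree $-1$. For $j\le4$, their $j$th derivatives are bounded by $CI_j$, where $I_j(x)=\int(d+|x-y|)^{-1-j}d\mu(y)$. Dyadic summation gives
\begin{equation}\label{pot}
 I_0\lesssim\Theta_2^{1/2},\qquad I_1\lesssim\sL\Theta_2,\qquad\norm{I_1}_{L^4}\lesssim\Theta_2^{3/4},\qquad I_j\lesssim d^{1-j}\Theta_2\quad(j\ge2).
\end{equation}
Two integrations by parts, using the antisymmetry in $D$, show that
\[
 \Bigl|\int D(g,\nabla^2v,\nabla^2w)\,dx\Bigr|\lesssim\int|\nabla^2g||\nabla v||\nabla w|\,dx.
\]
For $v,w\in\{\varphi,\varphi'\}$ this is $O(\eps_1\Theta_2^{3/2})$, and the left side vanishes when $g=I$. Positivity of $\sN$ gives
\[
 0\le D(g,\sN,\sN)=2D(g,\sN,\nabla^2\varphi)-D(g,\nabla^2\varphi,\nabla^2\varphi)+D(g,\sN',\sN').
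\]
The last term has integral at most $\norm{\tr\sN'}^2-(1-C\eps_1)\norm{\sN'}^2$. Since $\divg\divg\sN'=0$, we also have $\int D(I,\sN',\nabla^2\varphi')=\norm{\tr\sN'}^2$. Combining these facts, we get
\begin{equation}\label{null}
 \int D(g,\sN,\nabla^2(2\varphi+\varphi'))\,dx\ge\tfrac12\norm{\sN'}^2-C\eps_1\Theta_2^{3/2}.
\end{equation}
Moving $S_d$ from $\sN$ onto $2\varphi+\varphi'$ changes the left side by at most
\[
 Cd\,\norm{I_2}_\infty\sup_z\int|\nabla g(x+z)|\,d\mu\lesssim\eps_1\Theta_2^{3/2}.
\]
Here we used \eqref{trace} and $|\nabla^jg|\lesssim(\nabla^jg)^\sharp+d(\nabla^{j+1}g)^\sharp$ on cubes of side $d$. Finally, $\inc g$ is divergence free and so does not see $\nabla^2\varphi$:
\[
 \Bigl|\int\inc g(\nu,\nu)\,d\mu\Bigr|=|\pair{S_d^{-1}\inc g}{\sN'}|\lesssim\eps_1\norm{\sN'}.
\]
Put $\chi_3=\delta_1(\sL\Theta_2)^{-1/2}S_d(2\varphi+\varphi')$. Completing the square in $\norm{\sN'}$ yields
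\begin{equation}\label{loss}
 \int\bigl(D(g,\nabla^2\chi_3,\nu\otimes\nu)+\tfrac12\inc g(\nu,\nu)\bigr)d\mu
 \ge-C\eps_1^2\delta_1^{-1}(\sL\Theta_2)^{1/2}-C\eps_1\Theta_2.
\end{equation}

\emph{The function $k$.} By \eqref{trace}, the terms of \eqref{b2} involving $F$ and $g$ are bounded by a $C\eps_1$-small function $F'$. In view of \eqref{pot}, conditions \eqref{b1} and \eqref{b2} hold with
\[
 k=\frac C\delta\,F'*(d^{-3}e^{-|\cdot|/d})
 +\frac{C\delta_1^2}\delta\bigl(\sL\varrho_1^{-3/2}+\sL^{-1}\varrho_2^{-2}+d^2\varrho_2^{-4}+\Theta_2\bigr).
\]
Then $\int k\,d\mu\lesssim\delta^{-1}(\eps_1+\delta_1^2)\Theta$. Choose $\delta_1$ small and then $\eps_1$ small. The gain \eqref{gain}, together with $\delta\sL$, exceeds the sum of $\int k\,d\mu$ and the loss in \eqref{loss}.
\end{proof}

\section{Local recovery of the metric}\label{s:loc}

\subsection{Two equations on a Hadamard manifold}
Let $(X,\tilde g)$ be a smooth, complete, simply connected three-manifold, and let $0<\beta<1$. Suppose that a $1$-Lipschitz function $\ell\ge\ell_0$ and $\kappa=\ell^{-6}$ satisfy
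\begin{equation}\label{hyp1}
 K\le-\kappa,\qquad|\nabla^j\Rm|\le\ell^{-4-j-\beta}\quad(j\le2),\qquad
 \int\kappa v^2\le2\int|\nabla v|^2\quad(v\in C_c^\infty).
\end{equation}
Consider symmetric operators
\begin{equation}\label{hyp2}
 \mathcal L_j=\Delta+\divg\mathsf B_j\nabla+b_j,\qquad
 |\mathsf B_j|+|\divg\mathsf B_j|+|b_j|\le\ell^{-3-\beta}.
\end{equation}
On $X\times X$, the indices $1$ and $2$ refer to the variables $x$ and $y$. Let $\rho$ be the distance from $x$ to $y$ and $\Pi$ the parallel transport from $y$ to $x$. Put $\nabla_c=\nabla_1+\Pi\nabla_2$.

Fix a smooth positive nonincreasing function $\omega$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $s^{-1-\beta/10}$ for large $s$. Define $\psi=\psi(\rho)$ by $\psi(0)=\psi'(0)=0$ and $\psi''=\tau^{-1}\omega(\rho/\tau)$. This weight is smooth and grows linearly. Set $P_j=e^{-\psi}\mathcal L_je^\psi$.

\begin{prop}\label{solve}
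There are constants $\tau,\ell_0,C$, depending only on $\beta$, for which the following holds. Let $\alpha\in L^2(X\times X)$ satisfy $P_1\alpha=0$ and
\[
 |\pair\alpha v|^2\le\norm v_*^2:=\int\Bigl(\kappa(y)(v^2+|\nabla v|^2)+\frac{|\nabla_cv|^2}{1+\rho^2}\Bigr),\qquad v\in C_c^\infty.
\]
Then there is $w\in H^2(X\times X)$ with $P_1w=0$, $P_2w=\alpha$ and $\norm w\le C$.
\end{prop}

The proof is in Appendix~\ref{a:est}.

\subsection{Construction of the Hadamard metric}
We return to a matched pair and first extend it from $B_1$ to $\R^3$. Let $\vartheta\in C_c^\infty(B_{3/2})$ be one near $\overline B_1$. The field $\divg(\vartheta(A_1-I))$ is supported in an annulus and is orthogonal to the rigid motions. It is therefore the divergence of a symmetric tensor $S$, supported in $1<|x|<3/2$, with $\norm S_{W^{2,p}}\lesssim\eps$. To see this, use Bogovski\u\i's operator~\cite{Gal} to find a solution $S'$ without symmetry. Use it again to solve $\p_kT_{ijk}=S'_{ij}-S'_{ji}$ with $T_{ijk}=-T_{jik}$, and put
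\[
 S_{ij}=S'_{ij}-\tfrac12\p_k(T_{ijk}-T_{ikj}-T_{jki}).
\]
Set $h=\vartheta(A_2-A_1)$. Replace $A_1$ by $I+\vartheta(A_1-I)-S$, and then $A_2$ by $A_1+h$. Nothing changes in $B_1$, and now $\divg A_1=0$ on $\R^3$.

By a Neumann series, there are five global solutions $u$ of $L_1u=0$ whose Hessians differ from a fixed basis of the constant trace-free symmetric matrices by $O(\eps)$ in $W^{2,p}(\R^3)$. We call them the \emph{test solutions}.

Put $\gamma=\beta=(p-2)/100$. We choose, in this order, $\eta$ small, $\delta\ll\eta^4$, $m_0$ large and $\eps$ small. For a parameter $a\ge1$ define
\[
 \Psi(t)=\int_0^ae^{-\xi(t-t_1)}d\xi,\qquad
 \Phi=m_0\bigl(1+|x|^2+\Psi(t(x))\bigr),\qquad\lambda_0=e^\Phi,\qquad d=\lambda_0^{-2/3+\gamma}.
\]
All estimates will be uniform in $a$. We write $f\lessapprox f'$ if $f\le\lambda_0^{C\eta}f'$ with $C$ absolute. For large $m_0$ this notation absorbs fixed powers of $\Phi$ and constants depending on $\eta$ and $\delta$.

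Let $s=\min\{1,\max\{t-t_1,1/a\}\}$ and $\sigma=\eta s$. If $t\le t_1+1$, then $|\Psi^{(j)}|\asymp\Psi s^{-j}$ and $\Psi\gtrsim1/s$. Otherwise $\Psi$ and its derivatives are bounded. Hence $\sigma^{-1}\lesssim\Phi/\eta$, and $\Phi$ varies by a factor $1+O(\eta)$ on $B(x,10\sigma(x))$. For every plane and every metric uniformly close to $I$,
\begin{equation}\label{reserve}
 \tr_\pi\p^2\Phi+2\sigma^{-1}|\nabla^\perp\Phi|\gtrsim\Phi/s^2\qquad\text{in }B_4.
\end{equation}
Indeed, if $|\Psi'|\le100$, the term $|x|^2$ dominates $\Psi'\p^2t$ because $c_1$ is small, and $\Phi/s^2\lesssim m_0$. If $|\Psi'|>100$, then either the tangential or the normal component of $\nabla t$ has length at least $1/2$. In the first case use $\Psi''$, and in the second use $|\nabla^\perp\Phi|$. Outside $B_3$ we have $\p^2\Phi\ge2m_0I$.

The quantity in the continuity argument is
\[
 X_a=\norm{\lambda_0^{1.52}h}_{L^2(\R^3)}.
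\]

\begin{prop}\label{had}
Suppose that $X_a\le1$. There are a smooth metric $g'$ uniformly close to $I$, a smooth function $\lambda=\lambda_0^{1+O(\eta)}$ and a function $k\ge1$ such that
\[
 \tilde g=\lambda^2g',\qquad\kappa=k/\lambda^2,\qquad
 \mathcal L_j=(\det g')^{-1/2}\lambda^{-5/2}L_j\lambda^{1/2}
\]
satisfy \eqref{hyp1} and \eqref{hyp2} on $X=\R^3$. For the Christoffel symbols $\tilde\Gamma$ of $\tilde g$ and each test solution $u$,
\begin{equation}\label{gam}
 |\tilde\Gamma|+\bigl(\avg_{B(x,d')}|\p^3u|^6\bigr)^{1/6}\lessapprox\sqrt k\lessapprox1/d,
\end{equation}
where $d'$ is any value of $d$ on $B(x,4\sigma(x))$.
\end{prop}
\begin{proof}
Cover $B_3$ by balls $\mathcal B_i=B(x_i,\sigma_i)$, $\sigma_i=\sigma(x_i)$, with bounded overlap. Choose cutoffs $\zeta_i$ adapted to them such that $\sum\zeta_i^2\le1$, with equality on $B_3$. Let $A_{1,i}$ be the mollification of $A_1$ at scale $d(x_i)$ with an even kernel. Put
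\[
 A'=I+\sum\zeta_i^2(A_{1,i}-I),\qquad g'=(\det A')A'^{-1}.
\]
This metric is Euclidean outside $B_2$.

Fix $i$. Let $d_-$ and $d_+$ be dyadic lower and upper bounds for $d$ on $10\mathcal B_i$, with $d_+\lessapprox d_-$. On a cube $Q$ of side $d_+$ meeting $\mathcal B_i$, Sobolev's inequality gives
\[
 \sup_Q|A_j-A'|\lesssim\omega_Q+(\avg_{3Q}|h|^2)^{1/2},\qquad
 \omega_Q=d_+^2\bigl(\avg_{3Q}(|\p^2A_1|^p+|\p^2A_2|^p)\bigr)^{1/p}.
\]
Evaluate $\lambda_0$ at $x_i$, and put $F_Q=(\lambda_0^{1+\gamma}\omega_Q)^p+\lambda_0^{2+2\gamma}\avg_{3Q}|h|^2$. Since $X_a\le1$,
\[
 \sum_Qd_+^2F_Q\lessapprox\lambda_0^{(2-p)/3+(3p-1)\gamma}+\lambda_0^{-1/3+2\gamma}.
\]
Both exponents are negative, so the sum is small when $m_0$ is large. This is where we need $p>2$.

Rescale $\mathcal B_i$ to the unit ball and cut off $g'-I$ outside it. Apply Proposition~\ref{bend} with scale $d_-/\sigma_i$ (rounding $\sigma_i$ to a dyadic number). For $F$ take the rescaling of $\sigma_i^2\bigl(\sum F_Q1_Q+\sum_u((\p^3u)^\sharp)^2\bigr)$, formed with the cubes of side $d_+$ meeting $\mathcal B_i$. We obtain functions $\chi_i$ and $k_i$, with $\sL\asymp\Phi$. Set
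\[
 \chi=\sum\zeta_i^2\chi_i,\qquad\lambda=e^{\Phi+\chi},\qquad k=1+\tfrac14\sum\zeta_i^2\sigma_i^{-2}k_i.
\]

Use \eqref{curv} with $v=\Phi+\chi$, together with
\[
 |\nabla^\perp v|^2\ge2\sigma^{-1}\bigl(|\nabla^\perp\Phi|-|\nabla\chi|\bigr)-\sigma^{-2}.
\]
By \eqref{b3} and \eqref{reserve}, the main terms are at least $3k+c\eta^2\Phi\sigma^{-2}$. The errors come from derivatives of the $\zeta_i$, from $\sigma^{-1}|\nabla\chi|$, and from the last term of \eqref{curv}. By \eqref{b1}, \eqref{b2} and the Cauchy--Schwarz inequality, they are at most $C\delta^{1/2}(k+\Phi\sigma^{-2})$. Outside the balls, convexity of $\Phi$ suffices. Thus $K_{\tilde g}\le-k/\lambda^2$. The metric is complete because $\lambda\ge1$.

From \eqref{b2} and \eqref{b3} we get $\sigma_i^{-2}k_i\lessapprox d^{-2}$. Then \eqref{b1} and \eqref{b2} give \eqref{gam} and
\[
 |\p k|\lessapprox k/d,\qquad|\p^jg'|+|\p^j\log\lambda|\lessapprox\sqrt k\,d^{1-j}\quad(1\le j\le4),\qquad
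 |A_j-A'|\lessapprox\lambda^{-1-\gamma}\sqrt k.
\]
For the last bound we used $z^2\le1+z^p$. The function $\ell=(\lambda^2/k)^{1/6}$ lies between $\lambda^{1/10}$ and $\lambda^{1/3}$. In the metric $\tilde g$ we therefore have
\[
 |\nabla\ell|\lessapprox\frac\ell{\lambda d}\lessapprox\lambda^{-\gamma},\qquad
 |\nabla^j\Rm|\lessapprox\frac{\sqrt k}{\lambda^2d}(\lambda d)^{-j}\lessapprox\lambda^{-\gamma}\ell^{-4-j}.
\]
This gives the curvature bounds in \eqref{hyp1}.

Similarly, $|b_j|\lessapprox\lambda^{-\gamma}\ell^{-4}$ and $|\mathsf B_j|\lesssim|A_j-A'|\lessapprox\lambda^{-\gamma}\ell^{-3}$. Also
$|\divg\mathsf B_j|\lesssim|\mathsf B_j|+\lambda^{-1}|\divg(A_j-A')|$. We have $|\divg A'|\lessapprox d^{1/2}$, since $A_1\in C^{1/2}$. The field $\divg A_2$ is $O(\eps)$ and is supported where $\lambda$ is bounded independently of $a$. Hence \eqref{hyp2} holds.

Finally, $\int(8|\nabla v|^2+\Scal v^2)$ is nonnegative for $g'$ by Sobolev's inequality, since $\norm{\Scal_{g'}}_{L^{3/2}}\lesssim\eps$. This property is conformally invariant, and $\Scal_{\tilde g}\le-6\kappa$. The last condition in \eqref{hyp1} follows.
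\end{proof}

\subsection{Improvement of the bound}
Below, $C_*$ denotes constants that may depend on $m_0$ but not on $a$ or $\eps$.

\begin{lem}\label{improve}
Suppose that $X_a\le1$. Let $|x_0|\le4r_1$ and $\mathcal B=B(x_0,\sigma(x_0))$. For each test solution $u$, the function $z=Tu-u$ satisfies
\[
 \norm{\p^2z}_{L^2(\mathcal B)}\le C_*\lambda_0(x_0)^{-1.57}.
\]
\end{lem}
\begin{proof}
In this proof $\lambda_0$ and $d$ are evaluated at $x_0$. Let $\varphi\in C_c^\infty(2\mathcal B)$, fix a coordinate index $i$, and put
\[
 R(x,y)=u(x)-u(y)-\p u(y)\cdot(x-y),\qquad\mathsf m=\lambda_0^{-5/2}(\norm\varphi+d\norm{\p\varphi}).
\]
Then $L_1R(\cdot,y)=0$. We solve
\begin{equation}\label{system}
 L_{1,x}W=0,\qquad L_{2,y}W=\p_i\varphi(y)R(x,y)
\end{equation}
in the form $W=\lambda(x)^{1/2}\lambda(y)^{1/2}e^\psi w$. This is the system of Proposition~\ref{solve}, with
\[
 \alpha=e^{-\psi}\lambda(x)^{-1/2}\lambda(y)^{-5/2}(\det g'(y))^{-1/2}\p_i\varphi(y)R(x,y).
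\]

\emph{The bound for $w$.} We have $|R|\lesssim\rho^2$, and volumes in $\tilde g$ grow at a small exponential rate. The part of $\alpha$ in $\rho\ge\lambda_0^\eta$ therefore has norm $O(\lambda_0^{-10})\norm{\p\varphi}$. It is negligible, because $\kappa\ge\lambda^{-2}$. Remove it with a smooth cutoff in $\rho$.

In the remaining region, $|x-y|\lessapprox\lambda_0^{-1}\ll d$ and $|R|\lessapprox\lambda_0^{-2}$. In particular, $\norm\alpha\lessapprox\lambda_0^{-7/2}\norm{\p\varphi}\le\mathsf m$. Let $R_d$ be the Taylor remainder of the mollification of $u$ at scale $d/4$, and let $\p_+=\p_{x_i}+\p_{y_i}$. By \eqref{gam},
\[
 |R_d|\lessapprox\lambda_0^{-2},\qquad|\p_+R_d|+d^{-1}|R-R_d|\lessapprox\lambda_0^{-1}\kappa(y)^{1/2}.
\]
The same estimate \eqref{gam} bounds $\p\log\lambda$, $\p g'$ and the covariant derivative of the coordinate field. Since $\nabla_c\rho=0$, it gives
\[
 |\p_+v|\lessapprox\lambda_0\bigl(|\nabla_cv|+\kappa^{1/2}|\nabla v|\bigr),\qquad
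 |\p_+\rho|+|\p\log\lambda|+|\p g'|\lessapprox\lambda_0\kappa^{1/2}.
\]
Write $\pair\alpha v$ in coordinates and substitute
\[
 (\p_i\varphi)R=\p_+(\varphi R_d)-\varphi\,\p_+R_d+(\p_i\varphi)(R-R_d).
\]
Integrate the first term by parts. The powers of $\lambda$ in $\alpha$ contribute $\lambda_0^{-3}$, each of the three terms contributes $\lambda_0^{-1}$, and passing from $L^2(dy)$ to $L^2(dV_{\tilde g})$ costs $\lambda_0^{3/2}$. Thus $|\pair\alpha v|\lessapprox\mathsf m\norm v_*$. Proposition~\ref{solve} gives a solution with $\norm w\lessapprox\mathsf m$.

\emph{Green's formula on the diagonal.} Put $S(\cdot,y)=(T-\Id)W(\cdot,y)$. Since $T$ fixes affine functions,
\[
 L_{2,x}S=-h(x):\p_x^2W,\qquad L_{2,y}S=\p_i\varphi(y)z(x).
\]
Let $\vartheta_0\in C_c^\infty(B_{3r_0/4})$ be one on $B_{r_0/2}$. Green's formula gives
\begin{equation}\label{green}
 \int z\,\p_i\varphi+\int\vartheta_0\,h:\p_x^2W(y,y)\,dy
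 =\int\p\vartheta_0\cdot A_2(\p_xS-\p_yS)(y,y)\,dy.
\end{equation}
This is the usual formula when $S$ is a product of functions of $x$ and of $y$. It extends by density, since $W$ is $H^2$ in $y$ with values in the $L_1$-solutions on $B_1$.

Interior estimates for \eqref{system} on $\tilde g$-balls of radius one give
\[
 |\p_x^2W(y,y)|\lesssim\lambda(y)^3\bigl\lVert|w|+|\alpha|\bigr\rVert_{L^2(B_{\tilde g}(y,1)^2)}.
\]
The second integral in \eqref{green} is thus at most $C\norm{\lambda^{3/2}h}(\norm w+\norm\alpha)$, and $\norm{\lambda^{3/2}h}\le X_a\le1$.

On the right of \eqref{green}, the integrand vanishes for $y\in\cH$. By \eqref{carrier}, this side is controlled by $W$ and $\p_yW$ on a bounded set where $t(x),t(y)>3t_1$. Near that set $\lambda$ and $\rho$ are at most $C_*$. Hence it is at most $C_*(\norm w+\norm\alpha)$. We have shown that
\[
 \Bigl|\int z\,\p_i\varphi\Bigr|\le C_*\lambda_0^{-5/2+C\eta}(\norm\varphi+d\norm{\p\varphi}).
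\]

The function $z$ is bounded in $H^4(B_{r_0/2})$, because $A_j\in W^{2,p}$ and the equations have nondivergence form. Mollifying $z$ at scale $1/\xi$, we obtain
\[
 \norm{\p^2z}_{L^2(\mathcal B)}\le C_*\lambda_0^{-5/2+C\eta}(\xi+d\xi^2)+C\xi^{-2}.
\]
Take $\xi=\lambda_0^{0.79}$, and recall that $\gamma<0.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Suppose that $X_a\le1$. Write $h=\varsigma A_1+h^\circ$, with $\varsigma$ scalar and $\tr h^\circ=0$. For each test solution, $h^\circ:\p^2u=-L_2z$. Lemma~\ref{improve} therefore gives $\norm{h^\circ}_{L^2(\mathcal B)}\le C_*\lambda_0^{-1.57}$.

Let $\varsigma_{\mathcal B}$ be the mean of $\varsigma$ on $\mathcal B$. From $\divg h=\divg A_1=0$ we get
\[
 \nabla\varsigma=-\divg\bigl(h^\circ+(A_1-I)(\varsigma-\varsigma_{\mathcal B})\bigr).
\]
Ne\v cas' inequality~\cite{Gal} then gives $\norm{\varsigma-\varsigma_{\mathcal B}}_{L^2(\mathcal B)}\lesssim\norm{h^\circ}_{L^2(\mathcal B)}$.

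For $|x_0|\le2r_1$, join $\mathcal B$ to a ball in $\cH$ by a chain of overlapping balls of the same kind, in the direction $-e_3$. On the last ball $\varsigma=0$. The function $\Psi$ increases along the chain, so $\lambda_0\ge\lambda_0(x_0)/C_*$ there. Since $\sigma^{-1}\lesssim\Phi/\eta$, the number of balls with $\Phi\le m$ grows only polynomially in $m$. Summing the differences of the means yields
\begin{equation}\label{better}
 \norm h_{L^2(\mathcal B)}\le C_*\lambda_0(x_0)^{-1.56}.
\end{equation}

If $\lambda_*$ is large, independently of $a$, then $\supp h\cap\{\lambda_0\ge\lambda_*\}$ lies in $\{t<2t_1\}$ and hence in $B_{r_1}$. Sum \eqref{better} over a cover of this set, and use $|h|\lesssim\eps$ elsewhere. The result is
\[
 X_a^2\le C_*\lambda_*^{-0.05}+C\eps^2\lambda_*^4.
\]
Choose $\lambda_*$ and then $\eps$ so that the right side is at most $1/4$ and $X_1\le1$. Since $X_a$ is continuous in $a$, it follows that $X_a\le1$ for all $a\ge1$. As $a\to\infty$, $\lambda_0\to\infty$ on $\{t<t_1\}$. Hence $h=0$ on this neighborhood of the origin.
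\end{proof}

\section{Global continuation}\label{s:glob}

\begin{thm}[Interior measurements]\label{global}
Let $N_j$ be compact connected smooth three-manifolds, with or without boundary. Let $g_j\in W^{2,p}$ and $q_j\in L^p$, $p>2$, and suppose that the Dirichlet inverses $G_j$ exist. Suppose that the coefficients agree on a common nonempty connected open set $O\subset N_j^\circ$ and that \eqref{Geq} holds. Then there are a $W^{3,p}_{\rm loc}$ diffeomorphism $J:N_1^\circ\to N_2^\circ$ and a positive $c\in W^{2,p}_{\rm loc}$ that satisfy \eqref{conclusion}, with $J=\Id$ and $c=1$ on $O$.
\end{thm}

Let $P_j$ now denote the two Poisson embeddings. Consider connected open sets $\cU\supset O$ carrying a local $W^{3,p}$ diffeomorphism $J:\cU\to N_2^\circ$ and a positive function $c$, such that \eqref{conclusion} holds and $P_1=c\,P_2\circ J$. By Section~\ref{s:P}, each such $J$ is injective, and any two such pairs agree where both are defined. Hence there is a largest one, which we fix.

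The Green operators correspond on all of $\cU$:
\begin{equation}\label{Gall}
 G_1F=c\,J^*G_2\bigl((c^{-5}F)\circ J^{-1}\bigr)\quad\text{in }\cU,\qquad\supp F\Subset\cU.
\end{equation}
Indeed, the difference solves the homogeneous equation in $\cU$, and it vanishes in $O$ by the symmetry of the $G_j$.

\subsection{Exclusion of boundary limits}
The following is an integral version of the curvature argument in \cite{CLLT}.

\begin{lem}\label{escape}
Let $\mathcal B\subset\cU$ be a coordinate ball, and let $x\in\p\mathcal B\cap N_1^\circ$. As one approaches $x$ along the radius, $J$ has a limit point in $N_2^\circ$.
\end{lem}
\begin{proof}
Otherwise the image of the radius tends to $\p N_2$. Choose $x_m\to x$ on it with $y_m=J(x_m)\to y\in\p N_2$, and let $t_m$ be the distance from $y_m$ to $\p N_2$. After a gauge change, $q_2=0$ near $y$. Then $G_2$ maps $L^4$ continuously into $C^1$ near $y$.

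The kernels $G_2(y_m,\cdot)/t_m$ converge weakly in $L^{4/3}$ to the kernel of $F\mapsto-\p_\nu G_2F(y)$. This limit is a nonzero solution in the interior, so it does not vanish on $O$. Choose $F\in C_c^\infty(O)$ such that $u_j=G_jF$ satisfy $du_2(y)\ne0$. For every other source $F'$, the quotient $G_2F'/u_2$ is bounded near $y$. Hence $u_1(x)=0$ would imply $P_1(x)=0$, and so $u_1(x)\ne0$.

The metric $\hat g_1=u_1^4g_1$ is nondegenerate and $W^{2,p}$ near $x$, and $J$ is an isometry from it to $\hat g_2=u_2^4g_2$. The image of the segment from $x_m$ to $x$ leaves $B(y_m,t_m/2)$, so $|x_m-x|\gtrsim t_m^3$. It follows that $B(y_m,c't_m)$, for a fixed small $c'$, is the image of a subset of $\mathcal B$ that shrinks to $x$. The integral of $|\Ric|^{3/2}$ for $\hat g_2$ over this ball therefore tends to zero.

On the other hand, with $u=u_2$,
\[
 \Ric_{\hat g_2}=\Ric_{g_2}-2u^{-1}\nabla^2u+u^{-2}(6\,du\otimes du-2|du|^2g_2).
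\]
The integral is unchanged if the norm and the volume are those of $g_2$. Since $\Ric_{g_2}\in L^p$ and $\nabla^2u\in L^3$, the first two terms tend to zero in $L^{3/2}(B(y_m,c't_m))$. The last has size $t_m^{-2}$, so its norm is bounded below. This is a contradiction.
\end{proof}

\subsection{Continuation in $Z$-coordinates}
\begin{proof}[Proof of Theorem~\ref{global}]
Suppose that $\cU\ne N_1^\circ$. Choose a ball in $\cU$ touching $\p\cU$ at an interior point $x$. By Lemma~\ref{escape}, there are $x_m\to x$ with $J(x_m)\to y\in N_2^\circ$. Then $P_1(x)$ is a positive multiple of $P_2(y)$.

Choose the same four sources for $Z$-coordinates $Z_1$ near $x$ and $Z_2$ near $y$. This is possible because, for a fixed denominator, both Jacobians are nonzero polynomials in the other three sources. We have $Z_2\circ J=Z_1$. Hence $J=Z_2^{-1}\circ Z_1$ on the component $\cU'$, containing a late $x_m$, of the intersection of $\cU$ with a small neighborhood of $x$.

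In these coordinates, after the gauge changes by the denominators, we have $A_1=A_2$ on $\cU'$. By \eqref{Gall}, the Green operators agree there too. The largest coordinate ball about $x_m$ in $\cU'$ touches $\p\cU$ at a point $x'$ inside the chart. A linear change and a dilation at $x'$ produce a matched pair with fixed $C_0$ and arbitrarily small $\eps$. Theorem~\ref{local} gives $A_1=A_2$ near $x'$. By unique continuation, the relation between $P_1$ and $P_2$ holds there as well. This contradicts the maximality of $\cU$.

Thus $J$ is defined on $N_1^\circ$. Interchange the two manifolds. Since the Poisson embeddings separate points up to scalars, the resulting map is the inverse of $J$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{cap} at $x_0\in\Gamma$, and then Theorem~\ref{global}. The map $J$ fixes the cap and so maps $M_1^\circ$ onto $M_2^\circ$. Near $x_0$ both potentials vanish, so the conformal factor is harmonic. It equals one on the cap, and hence near $x_0$. Thus $J$ is the identity there in boundary normal coordinates. Undoing the gauges of Lemma~\ref{cap} gives \eqref{conclusion} and the boundary conditions near $x_0$.

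For $f\in C_c^\infty(\Gamma)$, the solution $u_f^1-cJ^*u_f^2$ has zero Cauchy data near $x_0$, so it vanishes. Up to the gauge factor, the functions $u_f^2$ include the restrictions of all $G_2F$, and so they separate points up to scalars. Therefore $(J,c)$ does not depend on $x_0$, and the boundary conditions hold on all of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{helm}]
If both potentials equal the constant $q$, then $\Delta_{g_1}c=q(c-c^5)$. Thus $c-1$ solves a linear equation with a locally bounded potential and has zero Cauchy data on $\Gamma$. Hence $c=1$.
\end{proof}

\appendix
\section{The weighted estimate}\label{a:est}

We prove Proposition~\ref{solve}. The parameter $\tau$ is chosen first. The symbol $o(\cdot)$ refers to $\ell_0\to\infty$ with $\tau$ fixed, uniformly on $X\times X$. In cutoffs we replace $\ell$ by a comparable smooth function with $|\nabla^j\ell|\lesssim\ell^{1-j}$. Write
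\[
 [v]=|v|+|\nabla v|+|\nabla^2v|,\qquad\p_j=\nabla_j\rho\cdot\nabla_j.
\]

\subsection{The distance function}
Parametrize the segment from $x$ to $y$ by $s\in[0,\rho]$, and put
\[
 I=\int_0^\rho\kappa\,ds,\qquad e_1=\min_{v(0)=1}\int_0^\rho(v'^2+\kappa v^2)\,ds,\qquad E_1=e_1+\kappa(x).
\]
Define $e_2$ and $E_2$ in the same way from the other end. The second variation formula gives
\begin{equation}\label{hess}
 \nabla^2\rho(\xi,\xi)\ge\max\bigl\{e_1|\xi_1^\perp|^2,\ e_2|\xi_2^\perp|^2,\ \rho^{-1}|\xi_1^\perp-\Pi\xi_2^\perp|^2\bigr\},\qquad
 |\nabla_1\nabla_2\psi|\lesssim\frac1{1+\rho}.
\end{equation}
Directly from the definitions, $E_j=o(1)$ and
\begin{equation}\label{efacts}
 \min\{I,\rho^{-1}\}\lesssim e_j\le I,\qquad e_1\gtrsim\kappa(x)\min\{\rho,\ell(x)\},\qquad
 |\nabla\log E_j|\lesssim\frac1{1+\rho}+\frac1{\ell_0}.
\end{equation}
For the last bound, note that every point of the segment moves at most as far as the endpoints. Write
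\[
 h_j=\Delta_j\rho-2/\rho\ge0,\qquad H_j=\psi'h_j,\qquad m=\psi''+2\psi'/\rho,\qquad\varpi=\psi''+\min\{E_1,E_2\}.
\]
Then $n_j:=\Delta_j\psi=m+H_j$.

\begin{lem}\label{dist}
We have $h_1^2=o(e_1)$. If $\rho\le\ell(x)/2$, then $H_1/\ell+|\nabla H_1|=o(\ell^{-4})$ and $|\nabla\Pi|\lesssim\rho\ell^{-4}$. If $\rho\ge\ell(x)/4$, then
\begin{equation}\label{far}
 \Delta_1H_1=o(E_1),\qquad\Delta_2H_1=o(\sqrt{E_1E_2}),\qquad|\nabla_2H_1|^2=o(E_1\varpi).
\end{equation}
The same statements hold with the variables interchanged.
\end{lem}
\begin{proof}
Testing the index form with $(1-s/\rho)v$ times a parallel field gives $h_1\lesssim\int(v'^2+|\Rm|v^2)$ whenever $v(0)=1$. Let $v_1$ be the minimizer for $e_1$, so that $0\le v_1\le1$, and take $v=v_1e^{-s/S}$. By H\"older's inequality,
\[
 h_1\lesssim e_1+S^{-1}+\ell_0^{-\beta}e_1^{2/3}S^{1/3}.
\]
The choice $S=\ell_0^\beta e_1^{-1/2}$ proves the first claim. For $\rho\le\ell(x)/2$ the Jacobi equation is a small perturbation of the Euclidean one, and the second claim follows by differentiating it once.

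Now let $\rho\ge\ell(x)/4$. Along the segment, $\ell\le5\rho$, so $|\Rm|=o(\rho^2\kappa)$. Hence
\begin{equation}\label{low}
 \rho^{-2}\Bigl(h_j+\min\Bigl\{\rho^{-1},\int|\Rm|\Bigr\}\Bigr)=o(\min\{E_1,E_2\}),\qquad E_1\gtrsim\ell(x)^{-5}.
\end{equation}
Put $\Omega=\rho^2/2$, so that $H_1=(\psi'/\rho)(\Delta_1\Omega-3)$. We estimate the derivatives of $\Omega$ in normal coordinates at $x$ and $y$, in frames adapted to the segment.

\emph{Transverse derivatives.} Let $\theta$ be the unit tangent. Let $\mathsf k(Y,Y)\ge0$ be minus the curvature form of $\theta\wedge Y$, and put $\mathsf e(Y)=|Y'|^2+\mathsf k(Y,Y)$. Expand the energy of the path $\exp Y(s)$ in powers of the vector field $Y$. The quadratic term is $\frac12\int\mathsf e(Y)$. The cubic term $\mathcal C$ is a combination of $\int\nabla_Y\mathsf k(Y,Y)$ and $\int\Rm(\theta,Y,Y,Y')$. The quartic term $\mathcal Q$ has the schematic form
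\[
 \int\bigl((\nabla^2\Rm+\Rm^2)Y^4+\nabla\Rm\,Y^3Y'+\Rm\,Y^2Y'^2\bigr).
\]
The minimum of the energy with given endpoints is $\Omega/\rho$. Its third derivatives are the values of $\mathcal C$ on Jacobi fields. Its fourth derivatives are the values of $\mathcal Q$, minus scalar products of functionals $\mathcal C(Y_1,Y_2,\cdot)$. These products are taken in the dual of $H_0^1$ with the norm $(\int\mathsf e)^{1/2}$.

Under parallel transport along any geodesic, $\mathsf k(Y,Y)$ stays nonnegative, and its second derivative is $O(\mu^2|Y|^2)$ for a distance $\ell/2$, where $\mu^2=\kappa\ell^{-\beta}$. Glaeser's inequality for nonnegative functions gives $|\nabla\mathsf k(Y,Y)|^2\lesssim\mu^2|Y|^2\mathsf k(Y,Y)$. Polarizing, and using $|\Rm|\le\mu$, we obtain
\begin{equation}\label{cubic}
 |\mathcal C(Y_1,Y_2,Y_3)|\lesssim\sum_{\rm cyclic}\int\mu\,\mathsf e(Y_1)^{1/2}|Y_2||Y_3|.
\end{equation}

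Let $Y,\bar Y$ be Jacobi fields of length one at $x$ that vanish at $y$. Let $Z$ be a Jacobi field of length one at $y$ that vanishes at $x$. Since $(|Y|^2)''=2\mathsf e(Y)$ and $|Y|$ is convex,
\[
 |Y|\le1-s/\rho,\qquad|Z|\le s/\rho,\qquad\int s\,\mathsf e(Y)=\int(\rho-s)\,\mathsf e(Z)=\tfrac12.
\]
If $Y$ is transverse, then $|Y|\le v_1$ by comparison. Interior estimates for the Jacobi equation on intervals of length comparable to $\ell$ then give
\[
 |Y|+\ell|Y'|\lesssim1,\qquad\int\kappa(|Y|+\ell|Y'|)^2\lesssim e_1,
\]
and likewise for transverse $Z$. For transverse fields it follows that $\mathcal Q(Y,Y,\bar Y,\bar Y)=o(E_1)$ and $\mathcal Q(Y,Y,Z,Z)=o(\sqrt{E_1E_2})$.

Let $\Xi\in H_0^1$ with $\int\mathsf e(\Xi)=1$. Then $|\Xi|^2\le s(\rho-s)/\rho$. For transverse fields, \eqref{cubic} and the Cauchy--Schwarz inequality give $\mathcal C(Y,\bar Y,\Xi)^2=o(E_1)$, $\mathcal C(Z,Z,\Xi)^2=o(E_2)$ and
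\[
 \mathcal C(Y,Z,\Xi)^2\lesssim\int\mu^2\Bigl(\frac{\rho-s}\rho|Z|^2+\frac s\rho|Y|^2+|Y|^2|Z|^2\Bigr)=o(\sqrt{E_1E_2}).
\]
In the last step we used $\int s\kappa|Y|^2\le\frac12$, its analogue for $Z$, and \eqref{efacts}. Thus the transverse fourth derivatives obey the first two bounds in \eqref{far}.

For transverse $Y$ and arbitrary $Z$, \eqref{cubic} gives
\[
 \mathcal C(Y,Y,Z)^2\lesssim\rho^{-1}\int\mu^2|Y|^2\le(\min\ell)^{-\beta}E_1/\rho,
\]
where the minimum is over the segment. If $I\ge1/\rho$, then $\varpi\gtrsim1/\rho$. Otherwise $\min\ell\gtrsim\rho^{1/5}$, and we use $\psi''\gtrsim_\tau\rho^{-1-\beta/10}$. In both cases the right side is $o(E_1\varpi)$.

\emph{Radial derivatives.} Let $a,c$ be indices at $x$, let $u$ be the index of $\nabla_1\rho$, and let $i$ be any index. The matrix $\mathsf S=(\Omega_{ac})-\Id$ is nonnegative, annihilates $\nabla_1\rho$, and has trace $\rho h_1$. Also $|\nabla_1\nabla_2\Omega|\lesssim1$. Differentiating $|\nabla_1\Omega|^2=2\Omega$ gives, with no sum in $i$,
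\begin{align*}
 \rho\,\Omega_{uai}&=-\mathsf S_{ac}\Omega_{ci}+O(\rho^2|\Rm|),\\
 \rho\,\Omega_{uuii}&=-2\Omega_{ai}\Omega_{uai}+O\bigl(\rho^2|\nabla\Rm|+\rho(1+\rho h_1)|\Rm|\bigr).
\end{align*}
The curvature is evaluated at $x$, and the errors are absent if $i$ is an index at $y$. In particular $\Omega_{uui}=0$ in that case. The same identities hold with $x$ and $y$ interchanged. From $|\nabla_2\Omega|^2=2\Omega$ and the Jacobi equation we also get
\[
 \rho\,\p_2\Delta_1\Omega=\rho h_1+3-|\nabla_1\nabla_2\Omega|^2,\qquad
 0\le3-|\nabla_1\nabla_2\Omega|^2\lesssim\min\Bigl\{1,\rho\int|\Rm|\Bigr\}.
\]
The remaining terms of $\Delta_1H_1$, including those from $\psi'/\rho$ and from the coefficients of $\Delta_1$, are therefore bounded by a constant times
\[
 h_1(h_1+\rho^{-1})^2+|\Rm|(h_1+\rho^{-1})+|\nabla\Rm|.
\]
Those of $\Delta_2H_1$ are bounded by $h_1h_2/\rho$ and the quantities in \eqref{low}. The remaining term of $\nabla_2H_1$ is $O(h_1/\rho)$. By \eqref{low} and $h_j^2=o(e_j)$, all of them obey \eqref{far}.
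\end{proof}

\subsection{The basic identity}
Let $f_1,f_2\in C_c^\infty(X\times X)$. Put
\[
 f=f_1+f_2,\qquad\dot f=\p_1f_1+\p_2f_2,\qquad U=\nabla_1f_1-\Pi\nabla_2f_2-f\nabla_1\psi.
\]
The radial component of $U$ is $\dot f-\psi'f$. Write $P_j=P_j^0+V_j$, where
\[
 P_j^0=e^{-\psi}\Delta_je^\psi=\Delta_j+\psi'^2+\mathsf A_j,\qquad\mathsf A_j=2\psi'\p_j+n_j=-\mathsf A_j^*.
\]
Since $P_1^0$ and $P_2^0$ commute,
\begin{equation}\label{sig}
 \norm{P_1^{0*}f_1+P_2^{0*}f_2}^2-\norm{P_1^0f_1}^2-\norm{P_2^0f_2}^2-2\pair{P_2^0f_1}{P_1^0f_2}
 =-2\sum_{j,k}\pair{[P_j^0,\mathsf A_k]f_k}{f_j}.
\end{equation}
To compute the right side, write $\psi_{jk}=\nabla_j\nabla_k\psi$ and use the four identities
\begin{gather*}
 -\pair{[\Delta_j,\mathsf A_k]v}w=\int2\psi_{jk}(\nabla_jv,\nabla_kw)+2\psi_{jk}(\nabla_jw,\nabla_kv)+\nabla_jn_k\cdot\nabla_j(vw),\\
 [\psi'^2,\mathsf A_k]=-4\psi'^2\psi'',\qquad[\mathsf A_1,\mathsf A_2]=2\psi''(\mathsf A_2-\mathsf A_1),\\
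 \int\psi_{12}(\nabla_1f_2,\nabla_2f_1)-\psi_{12}(\nabla_1f_1,\nabla_2f_2)=\int f_1(\nabla_2n_1\cdot\nabla_2f_2-\nabla_1n_2\cdot\nabla_1f_2).
\end{gather*}
Together with $\Delta_2n_1=\Delta_1n_2$, they show that \eqref{sig} equals $\mathcal P+\mathcal R$. Here, with $\xi=(\nabla_1f_1,\nabla_2f_2)$,
\begin{align*}
 \mathcal P&=8\int\psi'\,\nabla^2\rho(\xi,\xi)+\psi''(\dot f-\psi'f)^2\ \ge\ 8\int\psi''|U|^2,\\
 \mathcal R&=\mathcal S_1(n_1)+\mathcal S_2(n_2)-8\int\bigl(\psi''(n_1f_1+n_2f_2)f+\psi'\psi'''f^2\bigr),\\
 \mathcal S_1(n)&=\int2\nabla_1n\cdot\nabla_1(f_1^2)+2\nabla_2n\cdot\nabla_2(f_1f_2)+4\nabla_2n\cdot(f_1\nabla_2f-f\nabla_2f_1),
\end{align*}
and $\mathcal S_2$ is obtained by interchanging the indices. For the radial function $m$, one more integration by parts gives
\begin{equation}\label{mm}
 \mathcal S_1(m)+\mathcal S_2(m)=\int8m'f\dot f+2f(f_1\Delta_1m+f_2\Delta_2m).
\end{equation}

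\subsection{The a priori estimate}
Define
\begin{gather*}
 Q=\norm{P_1^*f_1+P_2^*f_2}^2+\norm{P_2f_1-P_1f_2}^2,\qquad\cE=Q+\mathcal P+\sum_{j,k}\norm{P_jf_k}^2,\\
 \cN=\int E_1[f_1]^2+E_2[f_2]^2+\varpi[f]^2+\psi''\bigl(|\nabla_cf_1|^2+|\nabla_cf_2|^2\bigr).
\end{gather*}
We shall prove that $\cN\le C_\tau Q$. Call a term \emph{negligible} if it is $o(\cE+\cN)$. We use interior elliptic estimates for $P_1+P_2$ on unit balls freely; all our weights vary by a bounded factor on such balls. Note also that
\begin{equation}\label{cder}
 \nabla_cf_1=U+f\nabla_1\psi+\Pi\nabla_2f.
\end{equation}

\emph{Step 1: the terms $\mathcal S_j(H_j)$ are negligible.} Split $H_1$ by a cutoff in $\rho/\ell(x)$ with transition in $[1/4,1/2]$. For the outer part, integrate the first two terms of $\mathcal S_1$ by parts and apply Lemma~\ref{dist}.

Let $H$ be the inner part. There $E_1\asymp E_2\asymp(1+\rho)\kappa$, so $|\nabla H|^2=o(E_1\psi'')$. Since $f_1f_2=f_1f-f_1^2$, the only term not containing $f$ is
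\[
 2\int\nabla_1H\cdot\nabla_1(f_1^2)-\nabla_2H\cdot\nabla_2(f_1^2).
\]
Up to $O\bigl(\int|\nabla H||f_1||\nabla_cf_1|\bigr)$, this equals $2\int\Pi\nabla_2H\cdot\nabla_1(f_1^2)-\nabla_1H\cdot\Pi\nabla_2(f_1^2)$. On integrating by parts, the second derivatives of $H$ cancel. What remains is $O\bigl(\int|\nabla\Pi||\nabla H|f_1^2\bigr)$, which is negligible.

\emph{Step 2: the perturbations $V_j$ are negligible.} We have $|V_1v|+|V_1^*v|=o(\kappa(x)^{1/2})[v]$, which disposes of $V_jf_j$ and $V_j^*f_j$. It remains to treat
\[
 \pair{P_2f_1}{P_1f_2}-\pair{P_2^0f_1}{P_1^0f_2}=\pair{P_2f_1}{V_1f_2}+\pair{V_2f_1}{P_1f_2}-\pair{V_2f_1}{V_1f_2}.
\]
The operators have divergence form, and $[\nabla_1+\nabla_1\psi,\nabla_2-\nabla_2\psi]=-2\psi_{12}$. Therefore
\begin{equation}\label{swap}
 \pair{P_2v}{V_1w}=\pair{V_1^*v}{P_2^*w}+o(1)\int\frac{\kappa(x)^{1/2}}{1+\rho}[v][w].
\end{equation}
The same formula holds with $V_2$ in place of $P_2$, with an additional factor $\kappa(y)^{1/2}$ in the error. Hence $\pair{V_2f_1}{V_1f_2}$ is negligible.

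Let $\zeta$ be a cutoff in $\kappa(x)\rho$, zero below $1$ and one above $2$. On $\supp(1-\zeta)$ we have $\kappa(x)\lesssim E_2$ by \eqref{efacts}, so $\pair{(1-\zeta)P_2f_1}{V_1f_2}$ is negligible. On $\supp\zeta$ we have $E_1,E_2\gtrsim1/\rho$, and the coefficients of $[P_2,\zeta]$ are $O(1/\rho)$. By \eqref{swap} with $v=\zeta f_1$, it suffices to show that
\[
 \int_{\supp\zeta}|P_2^*f_2|^2\lesssim\cE+\cN.
\]
Let $v=\zeta'f_2$, where $\zeta'$ is a similar cutoff equal to one near $\supp\zeta$. The case $f_1=0$ of the basic identity reads
\[
 \norm{P_2^{0*}v}^2=\norm{P_2^0v}^2+\int8\psi_{22}(\nabla_2v,\nabla_2v)+(8\psi'^2\psi''-2\Delta_2n_2)v^2.
\]
On $\supp\zeta'$ we have $\psi''+|\Delta_2n_2|\lesssim E_2$ by Lemma~\ref{dist}. Also $\psi_{22}(\xi_2,\xi_2)\le\nabla^2\psi(\xi,\xi)+C|\xi_1||\xi_2|/\rho$ by \eqref{hess}. The required bound follows. The term $\pair{V_2f_1}{P_1f_2}$ is symmetric.

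Combine these two steps with \eqref{sig} and \eqref{mm}. The other terms of $\mathcal R$ containing $H_j$ have the form $O(\psi'')H_jf_jf$ and are negligible. For $\rho\le\tau$ we have $\psi''=1/\tau$ and $m=3/\tau$. Thus, with $C$ independent of $\tau$,
\begin{equation}\label{pre}
 \cE\le2Q+\frac{24}{\tau^2}\int_{\rho\le\tau/4}f^2+\frac C\tau\int_{\rho\ge\tau/4}\psi''(f^2+\dot f^2)+o(\cE+\cN).
\end{equation}

\emph{Step 3: control of $f$.} Since $2\mathsf A_j=P_j^0-P_j^{0*}$, the quantity $\cE$ controls $\norm{2\psi'\dot f+mf}^2$ up to negligible terms. It also controls $\int\psi''(\dot f-\psi'f)^2$. For $\rho\ge\tau/8$ we have $\psi'\asymp1$. Together with \eqref{cder} and elliptic estimates, this gives
\begin{equation}\label{outer}
 \int_{\rho\ge\tau/4}\psi''\bigl([f]^2+\dot f^2+|\nabla_cf_1|^2\bigr)\le C\cE+o(\cN),
\end{equation}
again with $C$ independent of $\tau$.

Near the diagonal the constants matter. First compute in Euclidean space, with $b=1/\tau$, $\psi=b|x-y|^2/2$, and functions supported in $\rho\le\tau/2$. Let
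\[
 \mathsf D=\tfrac12(\nabla_1-\nabla_2)-b(x-y),\qquad\mathsf Z=(P_1^0-P_2^0)(f_1-f_2).
\]
Then $U=\mathsf Df+\frac12\nabla_c(f_1-f_2)$ and $P_1^0-P_2^0=-2\mathsf D^*\cdot\nabla_c$. Hence $\pair U{\mathsf Df}=\norm{\mathsf Df}^2-\frac14\pair{\mathsf Z}f$. The uncertainty principle gives $\norm{\mathsf Df}^2\ge6b\norm f^2$. Using $\norm U^2\ge\frac32\pair U{\mathsf Df}-\frac9{16}\norm{\mathsf Df}^2$, we find
\[
 8b\norm U^2+\sum_{j,k}\norm{P_j^0f_k}^2\ge45b^2\norm f^2-3b\pair{\mathsf Z}f+\tfrac14\norm{\mathsf Z}^2\ge36b^2\norm f^2.
\]

On $X$, perform the same computation with $\Pi\nabla_2$ in place of $\nabla_2$. Each integration by parts is against $f$ or $\mathsf Df$. The curvature errors are thus bounded by $C_\tau\int\ell^{-4}([f_1]+[f_2])[f]$ and are negligible. Apply the result to $\vartheta f_j$, where $\vartheta(\rho)$ is one for $\rho\le\tau/4$ and zero for $\rho\ge\tau/2$. The cutoff adds $f\nabla_1\vartheta$ to $U$ and, up to curvature errors, $2\nabla_1\vartheta\cdot\nabla_c(f_1-f_2)$ to $\mathsf Z$. These terms are controlled by \eqref{outer}. Therefore
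\[
 \frac{36}{\tau^2}\int_{\rho\le\tau/4}f^2\le(1+C\tau^{-1/2})\cE+o(\cE+\cN).
\]
Since $24<36$, we can fix $\tau$ large and absorb both integrals in \eqref{pre}. From now on constants may depend on $\tau$. We have proved
\begin{equation}\label{mid}
 \cE+\int\psi''\bigl([f]^2+|\nabla_cf_1|^2+|\nabla_cf_2|^2\bigr)\lesssim Q+o(\cN).
\end{equation}

\emph{Step 4: control of $f_1$ and $f_2$.} By \eqref{hess}, $\int_{\rho\ge1}E_1|\nabla_1^\perp f_1|^2\lesssim\cE$. Fix $R\gg\tau$. Multiply $P_1f_1$ by $E_1\p_1f_1$ and by $E_1f_1$, cut off to $\rho\ge R$, and integrate in $x$. In that region $\nabla_1^2\rho$, $n_1$ and $\nabla\log E_1$ are $O(1/R)+o(1)$. The main terms are $2\int E_1\psi'(\p_1f_1)^2$ and $\int E_1(\psi'^2f_1^2-|\nabla_1f_1|^2)$, respectively. Hence
\[
 \int E_1(f_1^2+|\nabla_1f_1|^2)\lesssim\cE+\int_{\rho\le2R}\kappa(y)(f_1^2+|\nabla_1f_1|^2)+o(\cN).
\]
Put $\bar f(y)=\int\vartheta_1(\rho)f_1\,dV(x)$, where $\vartheta_1\ge0$ is a nonzero cutoff supported in $\rho\le1$. A Euclidean harmonic function on a ball is controlled by its tangential derivatives on a surrounding annulus and by one radial mean. Apply this to $e^\psi f_1(\cdot,y)$ in normal coordinates, after subtracting a Newton potential. The last integral is then at most $C(\cE+\int\kappa\bar f^2)+o(\cN)$.

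Since $\nabla_c\rho=0$, an integration by parts in $x$ gives $|\nabla\bar f|\lesssim\int_{\rho\le1}(|\nabla_cf_1|+\ell^{-4}|f_1|)\,dV(x)$. The Hardy inequality in \eqref{hyp1} and \eqref{mid} now yield $\int\kappa\bar f^2\lesssim Q+o(\cN)$. The same argument applies to $f_2$. With elliptic estimates we conclude that $\cN\lesssim Q+o(\cN)$. Thus $\cN\lesssim Q$ for large $\ell_0$.

\subsection{Solvability}
We have $\norm{f_2}_*^2\lesssim\cN\lesssim Q$. By the Hahn--Banach theorem, there are $w,w'$ of bounded $L^2$ norm such that
\[
 P_1w+P_2^*w'=0,\qquad P_2w-P_1^*w'=\alpha
\]
weakly. The operator $\left(\begin{smallmatrix}\Delta_1&\Delta_2\\ \Delta_2&-\Delta_1\end{smallmatrix}\right)$ is self-adjoint with domain $H^2$. Our system differs from it by first-order terms and a small second-order term, both as a map $H^2\to L^2$ and as a map $L^2\to H^{-2}$. After adding a large imaginary constant, it is invertible in both senses. Hence $w,w'\in H^2$. Since $P_1$ and $P_2$ commute and $P_1\alpha=0$, density gives
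\[
 \norm{P_2^*w'}^2+\norm{P_1^*w'}^2=-\pair{P_1w}{P_2^*w'}+\pair{P_2w-\alpha}{P_1^*w'}=0.
\]
This proves Proposition~\ref{solve}. \qed

\section{The three-ball inequality}\label{a:three}

\begin{proof}[Proof of Lemma~\ref{three}]
Scale so that $r_1=1$, and let $r$ be the distance to the center. Because $p>2$, Sobolev's inequality on spheres shows that $a_0(r)=1+\sup_{|x|=r}|\nabla A|$ is bounded in $L^2(1/4,r_3)$. Extend it by $1$. For a large parameter $\tau$ put $\delta=\tau^{-3/4}$. Let $a$ be the convolution of $a_0$ with $\delta^{-1}\exp(-\sqrt{1+r^2/\delta^2})$, and let $A'$ be the mollification of $A$ at scale $\delta$. Nearby points can be joined by short paths transverse to the spheres. On compact subsets of $1/4<r<r_3$ we therefore have
\[
 |A-A'|\lesssim\delta a,\qquad|\nabla^{j+1}A'|+|a^{(j)}|\lesssim\delta^{-j}a,\qquad1\lesssim a\lesssim\delta^{-1/2}.
\]

Define $\varphi(r)$ by $\varphi'=-\exp(-M\int_0^ra)$, with $M$ a large constant. Then $\varphi''=Ma|\varphi'|$ and $c_M\le|\varphi'|\le1$. Let $P=e^{\tau\varphi}\divg A'\nabla e^{-\tau\varphi}$, with symmetric part $S$. For $w$ supported in the annulus, the commutator identity gives
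\[
 \norm{Pw}^2\ge\norm{Sw}^2+\int a\Bigl((cM-C)\tau^3|\varphi'|^3w^2-C\tau|\varphi'||\nabla w|^2-C_M\tau\delta^{-2}w^2\Bigr).
\]
Testing $Sw$ against $\tau a|\varphi'|w$ bounds the gradient term by $C\int\tau^3a|\varphi'|^3w^2$ and a small multiple of $\norm{Sw}^2$. For large $M$ and then large $\tau$, it follows that
\[
 \norm{Sw}^2+\int a(\tau^3w^2+\tau|\nabla w|^2)\lesssim\norm{Pw}^2.
\]
Both $A$ and $A'$ are divergence free. Replacing $A'$ by $A$ therefore produces an error bounded by $C\delta a(|\nabla^2w|+\tau|\nabla w|+\tau^2|w|)$. It is absorbed by elliptic estimates for $S$, since $\delta a\ll1$ and $\delta^2a\tau^4\lesssim\tau^{23/8}$.

Apply the estimate to $e^{\tau\varphi}v$ times a cutoff. Let the cutoff vary only within $\min\{r_2-r_1,1/2\}$ of $r_1$ on the inner side and within $(r_3-r_2)/2$ of $r_3$. For large $\tau$ we obtain
\[
 \norm v_{r_2}\lesssim e^{2\tau(r_2-r_1)}\norm v_{r_1}+e^{-c_M\tau(r_3-r_2)/2}\norm v_{r_3}.
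\]
Optimizing in $\tau$ proves the lemma.
\end{proof}

\end{document}
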